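\documentclass[11pt,a4paper]{report}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=28mm]{geometry}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\coker}{coker}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Sph}{\mathbb S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\sS}{\mathsf S}
\newcommand{\tmf}{\mathit{tmf}}
\newcommand{\ko}{\mathit{ko}}
\newcommand{\PL}{\mathrm{PL}}
\newcommand{\OO}{\mathrm O}
\newcommand{\GG}{\mathrm G}
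\newcommand{\eps}{\varepsilon}

\title{\bfseries Periodic Families, Exotic Spheres and\\ Positive Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\tableofcontents

\chapter*{Abstract}
\addcontentsline{toc}{chapter}{Abstract}

We study the question of which exotic spheres carry metrics of positive Ricci curvature. The Dirac operator rules out a $v_1$-periodic family of them, and index theory on loop space suggests that $v_2$-periodic families might be obstructed in the same way.

We prove that they are not, and that neither are the families of greater height. For every prime and every $h\geq 2$, all but finitely many members of any $v_h$-periodic family in the stable homotopy groups of spheres are represented by homotopy spheres, and every homotopy sphere representing one of them admits positive Ricci curvature. This applies, for example, to the $\beta$ and $\gamma$ families. It follows that in all sufficiently high dimensions the $2$-primary topological Witten genus takes the same values on homotopy spheres of positive Ricci curvature as on those of positive scalar curvature.

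The proof uses the bundle with fibre $SU(p)$ and the conjugation action, which is familiar as a model for the classifying space of the loop group. We show that its transfer is surjective in $v_h$-periodic homotopy for $h\geq 2$, and that exotic spheres which factor in a suitable way through a high power of this transfer have positive Ricci curvature.

\chapter{Introduction}

Killingback \cite{Killingback} introduced string structures so that a Dirac operator might be defined on the loop space of a manifold. The loop group bundles on which they live have since been studied in their own right, in particular by Murray and Stevenson \cite{MS} and by Vozzo \cite{Vozzo}. For a geometer, much of the attraction of such an operator is that it might do for Ricci curvature what the ordinary Dirac operator does for scalar curvature.

Recall that the index $\alpha(M)\in\pi_n\ko$ of a closed spin $n$-manifold vanishes if $M$ has positive scalar curvature \cite{Hitchin}, and that the converse holds when $M$ is simply connected and $n\geq5$ \cite{Stolz92}. H\"ohn and Stolz conjectured that the Witten genus, which is formally the index on loop space, vanishes for string manifolds of positive Ricci curvature \cite{Stolz96}. Behind this lies the question of whether positive Ricci curvature restricts a closed simply connected manifold any more than positive scalar curvature does.

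The classical test case is that of homotopy spheres. By Kervaire and Milnor \cite{KM}, the group $\Theta_n$ of these has a cyclic subgroup $bP_{n+1}$, consisting of the boundaries of parallelisable manifolds, and the quotient embeds in the cokernel of the $J$-homomorphism $\pi_nSO\to\pi_n^s$. Wraith \cite{Wraith} found metrics of positive Ricci curvature on all the spheres in $bP_{n+1}$ (see also \cite{BGN}). He also treated boundaries of plumbings of two disc bundles, which include the exotic $8$-sphere. Recent preprints obtain even positive sectional curvature in dimensions $8$, $9$ and $10$ \cite{GG1,HLY}, and on infinitely many spheres detected by the Eells--Kuiper invariant \cite{GG2}. As far as we know, however, spheres outside $bP_{n+1}$ have been shown to have positive Ricci curvature in only finitely many dimensions. Li \cite{Li} has shown that every homotopy sphere of dimension at least seven has positive Bakry--\'Emery Ricci curvature, but this condition does not see even $\alpha$.

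The stable homotopy groups of spheres are organised into $v_h$-periodic families, where $h\geq1$ is called the height. The invariant $\alpha$ detects families of height one. The Witten genus has a refinement with values in $\pi_n\tmf$ \cite{AHR}, and on homotopy spheres this detects many families of height two \cite{BMQ}. It is non-zero on the exotic $8$-sphere, but an isolated example says nothing about a family. It is natural, then, to ask whether Ricci curvature obstructs families of height two or more in the way that scalar curvature obstructs those of height one. Our main result, Theorem \ref{T:main}, answers this at every prime and every height.

\begin{quote}\itshape
Let $x_0,x_1,x_2,\ldots$ be a $v_h$-periodic family in $\pi_*^s$ with $h\geq2$. For all sufficiently large $t$ the class $x_t$ is represented by a homotopy sphere, and every homotopy sphere representing it admits a metric of positive Ricci curvature.
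\end{quote}

The metrics are core metrics in the sense of Burdick, so the conclusion passes to connected sums of such spheres. The theorem covers all but finitely many of the spheres $\beta_t$ at each prime $p\geq5$ and $\gamma_t$ at each prime $p\geq7$. It also shows that in high dimensions the $2$-primary topological Witten genus of a homotopy sphere gives no obstruction beyond $\alpha$ (Corollary \ref{C:tmf}).

We do not decide whether every homotopy sphere with $\alpha=0$ has positive Ricci curvature, since the method says nothing about the first members of a family, and we give no explicit bound on $t$. Also, the ordinary Witten genus of a homotopy sphere is zero, so our examples do not bear on the H\"ohn--Stolz conjecture itself.

There are three steps in the proof. Firstly, all the late members of a family are built from one compact set of diffeomorphisms of one fixed sphere $S^{k-1}$. This is the idea used at height one by Crowley, Schick and Steimle \cite{CS,CSS}. Secondly, regluing by these diffeomorphisms is compatible with positive Ricci curvature once we multiply by a manifold $F$ of positive Ricci curvature whose dimension is large but fixed. Here we use weighted metrics, following Lott \cite{Lott}, Reiser and Tripaldi \cite{RT} and Li \cite{Li}. Thirdly, we must find the factor $F$ inside the sphere, as the fibre of a bundle, in such a way that the regluing is constant along it. This is possible when the family factors through the transfer of the bundle.

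The bundle we need comes from loop groups. The classifying space of the loop group of $G$ is $G\times_GEG$, with $G$ acting by conjugation, and the classifying map of a loop group bundle is given by the holonomy of a Higgs field \cite[\S3.3]{Vozzo}. We take $G=SU(p)$ and divide the structure group by its centre. The transfer of the resulting bundle then hits an element of the $v_h$-periodic sphere whose value in Morava $E$-theory is
$$
(1-p^{h-1})(1-p^h).
$$
This is a unit for $h\geq2$. It vanishes for $h=1$, which is the case that Hitchin's theorem forbids.

In chapter 2 we collect the background on homotopy spheres, periodic families and Ricci curvature. In chapter 3 we construct the metrics from which our examples are glued. In chapter 4 we assemble these into core metrics on exotic spheres (Theorem \ref{T:geometric}). In chapter 5 we calculate the transfer and deduce the main theorem and its corollaries.

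We end with our conventions. Manifolds are smooth. Second fundamental forms of boundaries are taken with respect to the outward normal, so that a Euclidean ball is strictly convex. A symmetric $2$-tensor is identified with an endomorphism using the metric at hand, and inequalities between such a tensor and a number refer to its eigenvalues. The Laplacian is the trace of the Hessian, $g_{S^m}$ is the unit round metric and $\Sph$ is the sphere spectrum.

\chapter{Homotopy spheres, periodic families and caps}

In this chapter we state the known results which we shall use.

\section{Homotopy spheres and the Gromoll map}\label{S:spheres}

Let $n\geq7$. Framing a homotopy sphere gives a homomorphism $\Theta_n\to\coker J_n$ with kernel $bP_{n+1}$ \cite{KM}. We say that $\Sigma$ \emph{represents} $x\in\pi_n^s$ if it is sent to the coset of $x$. Smoothing theory identifies $\Theta_n$ with $\pi_n(\PL/\OO)$, and there is a fibration
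$$
\PL/\OO\to\GG/\OO\to\GG/\PL .
$$
The identity component $\mathrm{SG}$ of $\GG$ is equivalent to $\Omega_0^\infty\Sph$. The map $\mathrm{SG}\to\GG/\OO$ embeds $\coker J_n$ in $\pi_n(\GG/\OO)$, and up to sign the homomorphism above is the one induced by $\PL/\OO\to\GG/\OO$ (see \cite{Levine,MM}). We shall also use Sullivan's description of $\GG/\PL$ \cite[Chapter 4]{MM}. Localised at an odd prime it is $BSO$, and localised at $2$ its $4$-connected cover is a product of Eilenberg--MacLane spaces.

Write $\Diff_\partial(D^{k-1})$ for the group of diffeomorphisms of the disc which are the identity near the boundary. We let it act on $S^{k-1}$ through a hemisphere. A class in $\pi_{n-k}\Diff_\partial(D^{k-1})$ is represented by a compactly supported diffeomorphism of the open $(n-1)$-disc $\RR^{n-k}\times\operatorname{int}D^{k-1}$, and the corresponding twisted sphere defines the \emph{Gromoll map}
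$$
\lambda\colon\pi_{n-k}\Diff_\partial(D^{k-1})\to\Theta_n .
$$
If we cut an $n$-manifold along an embedded open $(n-1)$-disc and reglue by this diffeomorphism, we obtain its connected sum with the twisted sphere.

\begin{theorem}[Morlet; {\cite[Theorem 4.4]{BL}, \cite[Lemma 2.5]{CS}}]\label{T:Morlet}
For $k\geq7$ there is a homotopy equivalence $\Diff_\partial(D^{k-1})\simeq\Omega^k(\PL_{k-1}/\OO_{k-1})$ under which $\lambda$ becomes the stabilisation map $\pi_n(\PL_{k-1}/\OO_{k-1})\to\pi_n(\PL/\OO)$.
\end{theorem}

\section{Periodic families}\label{S:families}

Fix a prime $p$ and let $K(h)$ be Morava $K$-theory. A finite $p$-local spectrum $V$ has \emph{type} $h$ if $K(h)_*V\neq0$ and $K(j)_*V=0$ for $j<h$. For $h\geq1$ such a spectrum has a \emph{$v_h$-self map} \cite{HS}. This is a map $v\colon\Sigma^dV\to V$, with $d>0$, which is an isomorphism on $K(h)_*$ and is nilpotent on the other Morava $K$-theories.

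\begin{definition}\label{D:family}
A \emph{$v_h$-periodic family} is a sequence of classes
$$
x_t\colon S^{a+td}\xrightarrow{\ i\ }\Sigma^{td}V\xrightarrow{\ v^t\ }V\xrightarrow{\ y\ }\Sph,\qquad t=0,1,2,\ldots,
$$
where $V$ has type $h$, $v$ is a $v_h$-self map, and $i\in\pi_aV$ and $y$ are arbitrary stable maps.
\end{definition}

Let $L_{T(h)}$ be Bousfield localisation with respect to the telescope $v^{-1}V$, and put $\Sph_h=L_{T(h)}\Sph$. Kuhn \cite{Kuhn} proved that for a finite group $A$ the norm map from $L_{T(h)}\Sigma^\infty BA_+$ to the function spectrum $F(BA_+,\Sph_h)$ is an equivalence. Let
$$
[BA]\in\pi_0L_{T(h)}\Sigma^\infty BA_+
$$
be the class sent to $1$, and let $|BA|\in\pi_0\Sph_h$ be its image under $BA\to\mathrm{pt}$. The norm takes transfer to restriction, so the transfer to a subgroup $A'$ sends $[BA]$ to $[BA']$. For $A=C_p^{\,r}$, the image of $|BA|$ in the coefficients $\pi_0E_h$ of Morava $E$-theory is $p^{r(h-1)}$ \cite[Example 2.2.4]{CSY}.

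\section{Caps and core metrics}\label{S:caps}

\begin{definition}
A \emph{cap} is a compact connected Riemannian manifold with positive Ricci curvature and non-empty, strictly convex boundary. A closed manifold has a \emph{core metric} if the complement of an open disc can be made into a cap with round boundary.
\end{definition}

Weak convexity is enough to produce a cap. For we can multiply the metric by $e^{2\eta\psi}$, where $\eta>0$ is small and $\psi$ is a function of the distance to the boundary which is supported in a collar, vanishes on the boundary and has outward derivative $1$. This fixes the boundary metric and adds $\eta$ to the second fundamental form.

\begin{theorem}[{\cite{Perelman}; see \cite[Theorem 3.1 and Corollary 3.2]{Reiser}}]\label{T:glue}
Suppose two compact manifolds of positive Ricci curvature are glued by an isometry of boundary components, and that the sum of the second fundamental forms is positive definite. Then the union has a metric of positive Ricci curvature which agrees with the given ones outside an arbitrarily small neighbourhood of the seam. If both metrics are multiply warped products over an interval near the seam, with the same factors, then so is the new one.
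\end{theorem}

Gluing in a hemisphere shows that a manifold with a core metric has positive Ricci curvature. Core metrics were introduced by Burdick \cite{Burdick19,Burdick20}. In dimensions at least four they are preserved by connected sum, and for $m\geq4$ they exist on the boundary of any plumbing of $D^m$-bundles over $S^m$ along a tree \cite[Theorems 1.5 and B]{Reiser}. Since $\Theta_n$ is finite and $bP_{n+1}$ is generated by such a boundary, we have

\begin{theorem}[\cite{Burdick19,Burdick20,Reiser}]\label{T:subgroup}
For $n\geq7$ the homotopy spheres with core metrics form a subgroup of $\Theta_n$ containing $bP_{n+1}$.
\end{theorem}

\subsubsection{Curvature formulae}

For a function $f$ write $\Ric_f=\Ric+\Hess f$. Consider a metric $ds^2+\kappa_s$, let $\sS=\frac12\kappa_s^{-1}\kappa_s'$ be the shape operator of the slices and let $f=f(s)$. The normal, mixed and tangential blocks of $\Ric_f$ are, in that order,
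\begin{equation}\label{E:slice}
f''-\tr\sS'-\tr\sS^2,\qquad \dv\sS-d\tr\sS,\qquad \Ric(\kappa_s)-\sS'+(f'-\tr\sS)\sS .
\end{equation}

Next let $(F,g_F)$ have dimension $q$ and let $f$ be any function on $(W,g)$. The Ricci tensor of the warped product $g+\eps^2e^{-2f/q}g_F$ has no mixed block, and its blocks along $W$ and $F$ are
\begin{equation}\label{E:warp}
\Ric_f-\frac1q\,df\otimes df,\qquad \eps^{-2}e^{2f/q}\Ric(g_F)+\frac1q\left(\Delta f-|df|^2\right).
\end{equation}

Finally, let $\Gamma$ be a compact Lie group, $P\to K$ a principal $\Gamma$-bundle with connection, and $\Lambda$ a manifold on which $\Gamma$ acts isometrically. We write $b^2g_K+\mu^2g_\Lambda$ for the metric on $P\times_\Gamma\Lambda$ in which the horizontal and vertical spaces are orthogonal and are scaled by the constants $b$ and $\mu$. Suppose $K$ and $\Lambda$ are closed and have positive Ricci curvature. By \cite[9.70]{Besse} the vertical block of the Ricci tensor is at least $\mu^{-2}\Ric(g_\Lambda)$, the horizontal block is $b^{-2}(\Ric(g_K)+O(\mu^2/b^2))$ and the mixed block is $b^{-2}O(\mu/b)$. So there is a $c_0>0$ such that, whenever $\mu/b$ is small enough,
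\begin{equation}\label{E:variation}
\Ric(b^2g_K+\mu^2g_\Lambda)\geq c_0\left(b^{-2}\oplus\mu^{-2}\right).
\end{equation}
The fibres are totally geodesic, and the vertical projection has zero divergence.

\chapter{Necks and weighted metrics}

In this chapter we show how to make new caps from old ones, and how to insert a cap into the product of a round ball with a manifold of large dimension.

\section{Deformations and bundles of caps}

We begin by showing that the boundary metric of a cap matters only up to deformation. Results of this kind are in \cite{Perelman,Burdick20}, and we include the short proof.

\begin{lemma}\label{L:isotopy}
Let $X$ be a cap with boundary $(Y,\kappa^0)$, and let $\kappa^\tau$, $0\leq\tau\leq1$, be a smooth path of metrics of positive Ricci curvature. Then $X$ can be made into a cap with boundary $(Y,\kappa^1)$.
\end{lemma}

\begin{proof}
Consider the neck $ds^2+\eps^2s\,\kappa^{\delta\log s}$ for $1\leq s\leq e^{1/\delta}$. We have
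$$
\sS=\frac{1+O(\delta)}{2s},\qquad \sS'=-\frac{1+O(\delta)}{2s^2}.
$$
By \eqref{E:slice} there are $c,C>0$ such that, for all small $\eps$ and $\delta$, the normal block of $\Ric$ is at least $c/s^2$, the tangential block is at least $c/(\eps^2s)$ and the mixed block has norm at most $C\delta/(\eps s^{3/2})$. So the Ricci curvature is positive if we fix $\delta<c/C$ small. The far end is strictly convex. The end $s=1$ has metric $\eps^2\kappa^0$ and second fundamental form at least $-1$. Scaling lengths in $X$ by $\eps$ divides its second fundamental form by $\eps$, so for small $\eps$ we can glue by Theorem \ref{T:glue}. It remains only to rescale.
\end{proof}

Next we consider a bundle whose fibres are caps. The metrics on the fibres may vary, and this contributes negative Ricci curvature along the base which does not go away as the fibres shrink. We overcome it by stretching the base by a small negative power of the radius, a device familiar from the construction of open manifolds of positive Ricci curvature \cite{Wei}.

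\begin{proposition}\label{P:bundle}
Let $K$, $P$ and $\Lambda$ be as in \eqref{E:variation}, with $K$ connected and $\dim\Lambda\geq3$. Let $X\to K$ be a fibre bundle whose fibres $Z_x$ are caps, with metrics depending smoothly on $x$, and whose boundary is identified with $P\times_\Gamma\Lambda$ by fibrewise isometries. Then for all sufficiently small $\mu$ we can make $X$ into a cap with boundary metric $g_K+\mu^2g_\Lambda$.
\end{proposition}

\begin{proof}
Put $m=\dim\Lambda$ and $e=\dim K$. We first construct a neck
$$
ds^2+b(s)^2g_K+\delta^2s\,g_\Lambda,\qquad \log b=\beta(2s-\log s),\qquad M\delta^2\leq s\leq1 .
$$
As $b\geq1$, the estimate \eqref{E:variation} holds on every slice when $\delta$ is small. The shape operator is $1/(2s)$ vertically and $\beta(2-1/s)$ horizontally, and the latter is at most $\beta/s$ in absolute value. The mixed block in \eqref{E:slice} vanishes. If $e\beta<1/4$, the Ricci tensor is bounded below by the diagonal tensor whose normal, horizontal and vertical entries are
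$$
\frac{m/4-2e\beta}{s^2},\qquad
\frac{c_0}{b^2}+\frac{\beta}{s^2}\left(\frac m2-1-ms-e\beta\right),\qquad
\frac{c_0}{\delta^2s}-\frac m{s^2}.
$$
The first is positive. The second is positive for $s\leq1/(4m)$, and we fix $\beta>0$ so small that it is positive on $[1/(4m),1]$ as well. The third is positive provided $M>m/c_0$. The end $s=1$ is strictly convex.

Now divide all lengths by $\sqrt M\delta^2$. The inner end then has metric $T^2g_K+g_\Lambda$, where $T\to\infty$ as $\delta\to0$. Its second fundamental form is
\begin{equation}\label{E:inner}
\frac{\beta(1-2M\delta^2)}{\sqrt M}\ \text{ horizontally},\qquad -\frac1{2\sqrt M}\ \text{ vertically}.
\end{equation}
Fix $M>m/c_0$ so large that the second fundamental form of every $\partial Z_x$ exceeds $1/\sqrt M$.

We next construct a metric on $X$. Extend the connection on $\partial X$ to a horizontal distribution on $X$. Let $\psi$ be the smooth function which on each fibre solves $\Delta\psi=-1$ with zero boundary values. Give the vertical spaces their given metrics, and the horizontal spaces the metric $T^2e^{2\eta\psi}g_K$, the two being orthogonal. The boundary metric is $T^2g_K+g_\Lambda$.

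Take a local trivialisation near $x\in K$ and multiply the coordinates on the base by $T$. As $T\to\infty$ the metric converges in $C^2$, uniformly in $x$, to the warped product
$$
g_{Z_x}+e^{2\eta\psi}g_{\RR^e}.
$$
By \eqref{E:warp} the blocks of the Ricci tensor of this limit are $\Ric(Z_x)+O(\eta)$ and $\eta-e\eta^2|d\psi|^2$. The second fundamental form of its boundary is that of $\partial Z_x$ vertically and is $O(\eta)$ along $\RR^e$. Fix $\eta>0$ so small that both blocks are positive and this last term is less than $\beta/(2\sqrt M)$ in absolute value. Then for all small $\delta$ the metric on $X$ has positive Ricci curvature, and the sum of its second fundamental form with \eqref{E:inner} is positive. We glue by Theorem \ref{T:glue} and rescale, obtaining $\mu=\delta e^{-2\beta}$.
\end{proof}

\section{Removing a submanifold}

Let $B$ be a closed geodesic ball of radius less than $\pi/2$ in the unit sphere $S^l$, with metric $g_B$. Let $L$ be a closed connected submanifold of its interior, of codimension $k\geq3$ and with a normal framing. We would like to remove a tubular neighbourhood of $L$ and make the new boundary convex. This can be done if we ask only that $\Ric_f>0$ for some $f$. The construction is in the spirit of the local surgeries in \cite{RT}, but assumes nothing about the geometry of $L$.

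\subsubsection{Straightening the metric}

Make the framing orthonormal, and use it with the normal exponential map to identify a neighbourhood of $L$ with a neighbourhood of $L\times0$ in $L\times\RR^k$. Let $r$ be the distance to $L$, let $g_L$ be the induced metric and put $m=k-1$. The product metric
$$
g_0=g_L+dr^2+r^2g_{S^m}
$$
agrees with $g_B$ along $L$. Choose a cut-off $\chi$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and set
$$
g_\rho=g_B+\chi(r/\rho)(g_0-g_B).
$$
Uniformly for small $\rho$, the tensor $g_\rho-g_0$ and its first two derivatives are $O(r)$, $O(1)$ and $O(1/r)$. So for $g_\rho$ we have $|\Ric|\leq C/r$ and $\Delta\log r=(k-2)r^{-2}+O(r^{-1})$. Fix $r_0$, independent of $\rho$, such that
$$
\Delta\log r\geq\frac1{2r^2},\qquad |d\log r|^2\leq\frac2{r^2}\qquad\text{for }r\leq r_0 .
$$
Let $\vartheta$ be a smooth function on $B\setminus L$ which equals $-\log r$ for $r\leq r_0$ and vanishes near $\partial B$. Put
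$$
g=e^{2\beta\vartheta}g_\rho,\qquad f=(l-2)\beta\vartheta .
$$
The terms in $\Hess\vartheta$ cancel in the formula for a conformal change, leaving the identity of $2$-tensors
$$
\Ric_f(g)=\Ric(g_\rho)-\beta(\Delta\vartheta)g_\rho-(l-2)\beta^2d\vartheta\otimes d\vartheta,
$$
where $\Delta$ is the Laplacian of $g_\rho$. We take $2\rho<r_0$ and fix $0<\beta\leq1/(20l)$ so small that this is positive for $r\geq r_0$, where $g_\rho$ is round. For $r\leq r_0$ it is at least $\Ric(g_\rho)+\beta g_\rho/(4r^2)$. This is positive for $r\geq2\rho$, and also for $r\leq2\rho$ once we fix $\rho<\beta/(8C)$. So $\Ric_f>0$ on $B\setminus L$.

\subsubsection{Making the end convex}

Put $e=\dim L$ and $\tau=-\log r$, and use a dot for $d/d\tau$. For $r\leq\rho$ the pair $(g,f)$ has the form
\begin{equation}\label{E:ansatz}
\begin{gathered}
g=a(\tau)^2(d\tau^2+g_{S^m})+e^{2\beta\tau}g_L,\\
\dot a=-\sigma a,\qquad \dot f=e\beta+(m-1)(1-\sigma)+z,
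\end{gathered}
\end{equation}
with $\sigma=1-\beta$ and $z=0$. We now allow $\sigma$ and $z$ to be functions of $\tau$. With respect to arc length the shape operator is $-\sigma/a$ along $S^m$ and $\beta/a$ along $L$, and $f'-\tr\sS=(m-1+\sigma+z)/a$. By \eqref{E:slice}, $a^2\Ric_f$ is block diagonal, with blocks
\begin{align*}
&\dot\sigma+\dot z+(m-1)\sigma(1-\sigma)+\sigma z-e\beta^2&&\text{in the normal direction},\\
&\dot\sigma+(m-1)(1-\sigma)-\sigma z&&\text{along }S^m,\\
&\beta(m-1+z)+(ae^{-\beta\tau})^2\Ric(g_L)&&\text{along }L.
\end{align*}
We shall keep $z\geq0$ and $\sigma\geq-\beta$. Then $ae^{-\beta\tau}$, which initially equals $r$, does not increase. So the third block stays positive provided we begin at a small enough value of $r$. From there we vary $\sigma$ and $z$ smoothly in three stages.
\begin{enumerate}
\item Keeping $z=0$, lower $\sigma$ from $1-\beta$ to $\beta$, with $|\dot\sigma|\leq\beta/2$. The first block is at least $\beta/2-(e+1)\beta^2$ and the second is at least $\beta/2$.
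\item Keeping $\sigma=\beta$, raise $\dot z$ from $0$ to $1$ in unit time. The first block is at least $\beta-(e+1)\beta^2$ and the second is at least $1-2\beta$.
\item Keeping $\dot z=1$, lower $\sigma$ to $-\beta$ in unit time, with $|\dot\sigma|\leq4\beta$. Here $z\leq2$, so both blocks are at least $1-(2l+7)\beta$.
\end{enumerate}
All these bounds are positive. At the end the shape operator is $\beta/a$ in every direction, and we cut the manifold off there. This proves

\begin{lemma}\label{L:remove}
Let $W$ be the complement in $B$ of a small open tubular neighbourhood of $L$. There is a pair $(g,f)$ on $W$ with $\Ric_f>0$ which equals $(g_B,0)$ near $\partial B$ and for which the boundary component $H=L\times S^{k-1}$ is strictly convex.
\end{lemma}

\section{Inserting a cap}\label{S:insert}

We now trade the weight $f$ for a factor of large dimension, as in \cite{Lott}, and fill in the hole. The result is related to the surgery theorems of \cite{SY,Wraith,Reiser}. What matters for us is that the bound $q_0$ below does not depend on $F$ or on the cap.

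\begin{proposition}\label{P:insert}
Let $W$ and $H$ be as in Lemma \ref{L:remove} and let $\kappa$ be any metric of positive Ricci curvature on $H$. There is a number $q_0$ with the following property. Let $(F,g_F)$ be a closed manifold of positive Ricci curvature and dimension $q\geq q_0$, and let $X$ be a cap with boundary $(H\times F,\kappa+g_F)$. Then for all sufficiently small $\eps$ the manifold
$$
(W\times F)\cup_{H\times F}X
$$
has a metric of positive Ricci curvature equal to $g_B+\eps^2g_F$ near $\partial B\times F$.
\end{proposition}

\begin{proof}
We attach to $W$ a collar and then a horn.

\emph{The collar.} We use the fact, exploited in \cite{Li}, that a convex weight can pay for any expansion of the slices. Extend $(g,f)$ a little beyond $H$, so that $g=ds^2+\kappa_s$ with $\kappa_s'>0$ and $\Ric_f>0$ for $0\leq s\leq2\eta<1$. Let $\zeta(s)$ increase from $0$ to $1$ on $[\eta,2\eta]$ and be constant elsewhere. On $H\times[0,1]$ replace $\kappa_s$ and $f$ by
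\begin{equation}\label{E:collar}
(1-\zeta)\kappa_s+\zeta R^2s^2\kappa,\qquad (1-\zeta)f+C\chi(s).
\end{equation}
Here $\chi$ is smooth, vanishes for $s\leq0$ and has $\chi',\chi''>0$ for $s>0$. Fix $R$ so that $R^2s^2\kappa>\kappa_s$ on $[\eta,2\eta]$. Then $\sS>0$ throughout, so $\Hess\chi=\chi''\oplus\chi'\sS$ is positive definite for $s>0$. We may therefore fix $C>0$ so large that $\Ric_f>0$ on the whole collar. Near $s=1$ the metric is $ds^2+R^2s^2\kappa$ and $f$ depends only on $s$. Write $f_1$ and $c>0$ for its value and derivative at $s=1$.

\emph{The horn.} For a constant $A>0$ put $u_0=A/(2c)$, and consider on $H\times(0,u_0]$ the pair
$$
du^2+R^2(u/u_0)^4\kappa,\qquad f=f_1-A\log(u/u_0).
$$
Let $m=\dim H$ and suppose $\Ric(\kappa)\geq c_1>0$. Since $\sS=2/u$, formula \eqref{E:slice} shows that $u^2\Ric_f$ has normal block $A-2m$, no mixed block, and tangential block at least
$$
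\frac{c_1A^2}{4c^2R^2}-2A-4m .
$$
Fix $A$ so large that $\Ric_f\geq u^{-2}$. As $|df|=A/u$ on the horn and the other pieces are compact, we can choose $q_0>A$ such that $\Ric_f-q^{-1}df\otimes df>0$ on $W$, on the collar and on the horn for all $q\geq q_0$.

\emph{The gluing.} Now let $F$ and $X$ be given, and on each piece form the warped product $g+\phi^2g_F$ with $\phi=\eps e^{-f/q}$. On the horn $\phi$ is a constant times $\eps u^{A/q}$. So for small $\eps$ there is a unique $u_\eps<u_0$ with
$$
\phi(u_\eps)=R(u_\eps/u_0)^2,
$$
and $u_\eps\to0$ as $\eps\to0$. We keep the part of the horn where $u\geq u_\eps$.

The first block in \eqref{E:warp} is positive by the choice of $q_0$. The second is positive on $W$ and the collar when $\eps$ is small. On the horn it is $\phi^{-2}\Ric(g_F)+O(u^{-2})$. Since $A<q$ we have
$$
\phi(u)/u\leq\phi(u_\eps)/u_\eps=Ru_\eps/u_0^2\longrightarrow0,
$$
so this is positive too for small $\eps$.

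The ends $s=1$ and $u=u_0$ are isometric. The sum of their second fundamental forms is $1+2/u_0$ along $H$ and $(A/u_0-c)/q=c/q$ along $F$, so Theorem \ref{T:glue} applies. The end $u=u_\eps$ has metric $\phi(u_\eps)^2(\kappa+g_F)$ and second fundamental form at least $-2/u_\eps$. When $X$ is scaled to match, its second fundamental form is at least a positive constant times $u_\eps^{-2}$. So for small $\eps$ Theorem \ref{T:glue} applies here as well.
\end{proof}

\chapter{Core metrics from fibre bundles}

We shall apply Proposition \ref{P:insert} twice. The first application turns a compact family of diffeomorphisms into a family of caps. The second places a bundle of these caps inside a sphere.

\section{Twisted discs}

Let $Q$ be a compact manifold, possibly with boundary, and let $\varphi_x$, for $x\in Q$, be a smooth family of diffeomorphisms of $S^{k-1}$, where $k\geq3$. Let $D_x$ be the manifold obtained by attaching $D^k$ to one end of $S^{k-1}\times[0,1]$ by $\varphi_x$. These form a bundle over $Q$ with boundary $Q\times S^{k-1}$.

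\begin{lemma}\label{L:discs}
There is a number $q_0$, depending only on the family $\varphi$, with the following property. Let $F$ be a closed connected manifold of positive Ricci curvature and dimension at least $q_0$. Then the manifolds $Z_x=D_x\times F$ can be made into caps, smoothly in $x$ and invariantly under the isometries of $F$. The boundary metric is independent of $x$, and is the product of a round metric with a multiple of $g_F$.
\end{lemma}

\begin{proof}
We follow the proof of Proposition \ref{P:insert} with $l=k$, with $L$ a point and with $\kappa=\varphi_x^*g_{S^{k-1}}$. For $X$ we take the product of a hemisphere with $F$, made strictly convex as in section \ref{S:caps} and attached by $\varphi_x\times\mathrm{id}$.

Since $Q$ is compact, the constants $R$, $C$, $A$, $q_0$ and $\eps$ can be chosen independently of $x$, and \eqref{E:collar} is smooth in $x$. Beyond $s=2\eta$, use $\varphi_x$ to change the coordinate on $S^{k-1}$. The rest of the collar, the horn and $X$ then become doubly warped products of $g_{S^{k-1}}$ and $g_F$ which do not depend on $x$. Both seams lie in this region, so they can be smoothed once for all $x$, preserving the warped product form. Finally, near $\partial B\times F$ the metric is $g_B+\eps^2g_F$, which is weakly convex, and we make it strictly convex as before.
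\end{proof}

\section{Transfers and exotic spheres}

\begin{definition}
A bundle $\pi\colon E=P\times_\Gamma F\to J$ with compact structure group $\Gamma$ is \emph{admissible} if $J$ and $F$ are closed connected manifolds of positive Ricci curvature, $\Gamma$ acts isometrically on $F$, and we are given an equivariant trivialisation $TF\cong F\times U$ for some representation $U$ of $\Gamma$.
\end{definition}

For such a bundle $TE\cong\pi^*(TJ\oplus U)$, where $U$ now denotes the associated vector bundle. Choose a vector bundle $\xi$ over $J$, of large rank, and a trivialisation $TJ\oplus U\oplus\xi\cong\RR^j$. Then $E$ embeds in $\RR^j$ with normal bundle $\pi^*\xi$, and the Pontrjagin--Thom construction gives a map
\begin{equation}\label{E:collapse}
c\colon S^j\to\Th(\pi^*\xi)\to\Th(\xi).
\end{equation}
We regard these choices as part of the bundle. We can now prove our main geometric result.

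\begin{theorem}\label{T:geometric}
Let $Q$ be a finite pointed complex and $\varphi\colon Q\to\Diff_\partial(D^{k-1})$ a pointed map, with $k\geq7$. There is a number $q_0$ with the following property. For every admissible bundle with $\dim F\geq q_0$ there is an $N_0$ such that, for all $N\geq N_0$ and all pointed maps $w\colon\Sigma^N\Th(\xi)\to Q$, the homotopy sphere
$$
\Sigma_w=\lambda(\varphi\circ w\circ\Sigma^Nc)\in\Theta_{j+N+k}
$$
has a core metric.
\end{theorem}

\begin{proof}
Replacing $Q$ by a regular neighbourhood in a Euclidean space, we may assume that it is a compact manifold and that $\varphi$ is smooth. Let $q_0$ be given by Lemma \ref{L:discs}. Given the admissible bundle, let $Z_x$ be the caps of that lemma and let $(\Lambda,g_\Lambda)$ be their common boundary $S^{k-1}\times F$.

\emph{The choice of $N_0$.} The sphere bundle $J'=S(\xi\oplus\RR)$ has a metric $g_{J'}$ of positive Ricci curvature by \eqref{E:variation}. Let $L=S(\pi^*\xi\oplus\RR)$, which is the pull-back of $E$ to $J'$. It embeds in $\RR^{j+1}$ as the boundary of a tubular neighbourhood of $E$. After an isotopy we may assume that its bundle of open upper hemispheres is an open tubular neighbourhood $O$ of $E$ in $\RR^j\times0$. Put $l=j+k$, and frame $L$ in $\RR^l$ by its outward normal in $\RR^{j+1}$ and the last $k-1$ coordinate vectors. Along $O$ this is the standard framing of $\RR^j\subset\RR^j\times\RR^k$.

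Identify $\RR^l$ with the interior of a geodesic ball $B\subset S^l$ of radius $\pi/10$, and form $W$ as in Lemma \ref{L:remove}. The boundary $H=L\times S^{k-1}$ is the bundle over $J'$ with fibre $\Lambda$ associated to $P$. Choose a connection on $P$ and put $\kappa_\mu=g_{J'}+\mu^2g_\Lambda$. Fix $\mu_0$ such that $\kappa_\mu$ has positive Ricci curvature for all $\mu\leq\mu_0$. Let $N_0\geq2$ be a bound given by Proposition \ref{P:insert} for the metric $\kappa_{\mu_0}$. Nothing so far depends on $N$ or $w$.

\emph{The cap.} Let $N\geq N_0$ and $K=J'\times S^N$. The space $\Sigma^N\Th(\xi)$ is the one-point compactification of $\xi\times\RR^N$, which we identify with an open subset of $K$ using the upper hemispheres. After a homotopy, $w$ therefore defines a smooth map $K\to Q$ which takes the complement of a compact subset of $\xi\times\RR^N$ to the base point. Pull $P$ and its connection back to $K$, and let $X\to K$ be the bundle whose fibre over $x$ is $P_x\times_\Gamma Z_{w(x)}$.

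Its boundary is $H\times S^N$. By Proposition \ref{P:bundle} it is a cap with boundary metric $\kappa_\mu+g_{S^N}$ for some $\mu\leq\mu_0$, and by Lemma \ref{L:isotopy} we may take $\mu=\mu_0$. So by Proposition \ref{P:insert}, for small $\eps$,
$$
Y=(W\times S^N)\cup X
$$
has a metric of positive Ricci curvature which equals $g_B+\eps^2g_{S^N}$ near its boundary.

\emph{The diffeomorphism type.} By construction $Y$ is obtained by cutting $B\times S^N$ along $L\times S^N\times S^{k-1}$ and regluing each sphere $S^{k-1}$ by the diffeomorphism given by
$$
L\times S^N\to K\xrightarrow{\,w\,}Q\xrightarrow{\,\varphi\,}\Diff_\partial(D^{k-1}).
$$
This map has compact support in $O\times\RR^N$, and its extension by the identity to $\RR^j\times\RR^N$ represents $\varphi\circ w\circ\Sigma^Nc$. Since the framing is standard along $O$, the regluing takes place in the embedded open disc $\RR^j\times\RR^N\times\operatorname{int}D^{k-1}$, and it is the one which defines the Gromoll map. Hence, with a suitable orientation, $Y=(B\times S^N)\#\Sigma_w$.

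\emph{The core metric.} Put $n=l+N$ and give $S^n$ the metric
\begin{equation}\label{E:sphere}
dr^2+\sin^2r\,g_{S^{l-1}}+\omega(r)^2g_{S^N},\qquad0\leq r\leq\pi/2 .
\end{equation}
Here $\omega$ is concave, equals $\eps$ on $[0,\pi/4]$, and near $\pi/2$ equals $\eps'\sin((\pi/2-r)/\eps')$ for some $\eps'>0$. The curvature operator is diagonal, with eigenvalues
$$
1,\qquad\frac{1-\omega'^2}{\omega^2}>0,\qquad-\frac{\omega''}{\omega}\geq0,\qquad-\frac{\omega'\cot r}{\omega}\geq0 .
$$
The first occurs on all planes tangent to the $l$-dimensional base and the second on all planes tangent to $S^N$, so the Ricci curvature is positive.

A reflection of $S^{l-1}$ cuts $S^n$ into two discs with totally geodesic boundary. The interior of either disc contains an isometric copy of $(B\times S^N,g_B+\eps^2g_{S^N})$ in the region $r<\pi/4$. Replacing this by $Y$, and making the boundary strictly convex, we turn the complement of a disc in $\Sigma_w$ into a cap. Its boundary metric is \eqref{E:sphere} with $l-1$ in place of $l$. The functions $(1-\tau)\omega+\tau\cos r$ satisfy the same smoothness conditions and inequalities as $\omega$, so they join this metric to the round one through metrics of positive Ricci curvature. Lemma \ref{L:isotopy} now gives a core metric.
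\end{proof}

\chapter{The conjugation bundle and periodic families}

To use Theorem \ref{T:geometric} we need admissible bundles, with fibres of arbitrarily large dimension, whose maps $c$ lose no periodic information. In this chapter we find them and deduce the main theorem. Throughout, $V$, $v$, $i$ and $y$ are as in Definition \ref{D:family}, and $h\geq2$.

\section{The transfer of the conjugation bundle}

Let $\Gamma=PU(p)$ act on $G=SU(p)$ by conjugation. This preserves a bi-invariant metric, which has positive Ricci curvature. The left-invariant trivialisation $TG\cong G\times\fg$ is equivariant for the adjoint action on $\fg$. Embed $G$ equivariantly in a representation $R$, with normal bundle $\nu$. We obtain an equivariant map
\begin{equation}\label{E:PT}
S^R\wedge S^{\fg}\to\Th(\nu\oplus\fg)=\Th(\nu\oplus TG)=G_+\wedge S^R\to S^R .
\end{equation}
This is an equivariant stable map $S^\fg\to\Sph$, and taking homotopy orbits gives a map
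$$
\theta\colon B\Gamma^{\fg}\to\Sph
$$
from the Thom spectrum of the adjoint bundle. It is the transfer of $E\Gamma\times_\Gamma G\to B\Gamma$ followed by the map to a point.

\begin{proposition}\label{P:split}
For $h\geq2$ the map $L_{T(h)}\theta$ has a section.
\end{proposition}

\begin{proof}
Let $A\cong C_p\times C_p$ be the subgroup of $\Gamma$ generated by the cyclic permutation matrix and the diagonal matrix whose entries are the successive powers of $e^{2\pi\sqrt{-1}/p}$. The composite $S^0\to S^\fg\to\Sph$ is an $A$-equivariant stable map between spheres of dimension zero. So it is an element $z$ of the Burnside ring of $A$, and is determined by its degrees on the fixed points of the subgroups of $A$.

A proper subgroup is cyclic. It lies in a maximal torus and so fixes a non-zero vector in $\fg$, and the corresponding degree is $0$. On the other hand the two matrices act irreducibly on $\CC^p$. By Schur's lemma $\fg^A=0$ and $G^A$ is the centre of $G$, which has $p$ points. On $A$-fixed points \eqref{E:PT} is the collapse onto small discs about these points, each of which maps with degree one. So the degree for $A$ is $p$. Counting fixed points, we see that
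$$
z=[A/1]-\sum_{|A'|=p}[A/A']+p\,[A/A],
$$
where the sum is over the $p+1$ subgroups of order $p$.

The composite $\Sigma^\infty BA_+\to B\Gamma^\fg\xrightarrow{\theta}\Sph$ is therefore the same combination of transfers. By section \ref{S:families}, after localisation it sends $[BA]$ to
$$
u=1-(p+1)|BC_p|+p\,|BA|\in\pi_0\Sph_h .
$$
It suffices to show that $u$ is a unit. Its image in $\pi_0E_h$ is
$$
1-(p+1)p^{h-1}+p^{2h-1}=(1-p^{h-1})(1-p^h),
$$
which is $1$ modulo $p$ because $h\geq2$. So $1-u$ acts as zero in $K(h)$-homology. The ring spectrum
$$
T=\Sph_h\wedge V\wedge DV\simeq v^{-1}V\wedge DV
$$
is $K(j)$-acyclic for every $j\neq h$, including $j=\infty$. Hence the image of $1-u$ in $\pi_0T$ has zero Hurewicz image in every Morava $K$-theory, and by the nilpotence theorem \cite[Theorem 3]{HS} it is nilpotent. So $u$ acts invertibly on $T$. The cofibre of $u\colon\Sph_h\to\Sph_h$ is then both local and acyclic for $v^{-1}V$, and so it is zero.
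\end{proof}

We now pass to finite-dimensional bundles. Embed $\Gamma$ in $U(p^2)$ by its action on matrices. For $m>p^2$ let $P_m$ be the Stiefel manifold of unitary $p^2$-frames in $\CC^m$ and put $J_m=P_m/\Gamma$. The union of the $J_m$ is $B\Gamma$. Each $J_m$ is a simply connected homogeneous space of $SU(m)$, so it has positive Ricci curvature \cite{Nash}. The $r$-fold product
$$
E_{m,r}=(P_m\times_\Gamma G)^r\to J_m^r
$$
is therefore admissible, with fibre $G^r$ of dimension $r(p^2-1)$.

\begin{lemma}\label{L:factor}
For every $r\geq1$ there are $m$ and $t_0$ such that, for the map \eqref{E:collapse} of the bundle $E_{m,r}$, there is a stable map
$$
w_0\colon\Sigma^{a+t_0d-j}\Th(\xi)\to V\qquad\text{with}\qquad w_0\circ c=v^{t_0}\circ i .
$$
\end{lemma}

\begin{proof}
By Proposition \ref{P:split} the map $L_{T(h)}(\theta^{\wedge r})$ has a section. Localisation becomes an equivalence on smashing with $v^{-1}V$, so
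$$
\theta^{\wedge r}\wedge1\colon(B\Gamma^\fg)^{\wedge r}\wedge v^{-1}V\to v^{-1}V
$$
is onto on homotopy groups. Lift the image of $i$. Homotopy groups commute with the colimits over $m$ and over powers of $v$. So for some $m$ and $t_0$ the class $v^{t_0}i$ lifts to
$$
\pi_{a+t_0d}\big((J_m^{\fg})^{\wedge r}\wedge V\big).
$$
Atiyah duality identifies $(J_m^\fg)^{\wedge r}$ with the dual of $\Sigma^{-j}\Th(\xi)$, and $\Sigma^\infty(E_{m,r})_+$ with the dual of $\Sigma^{-j}\Th(\pi^*\xi)$. The dual of \eqref{E:collapse} is the transfer followed by the map to a point, that is, the restriction of $\theta^{\wedge r}$. So the adjoint of the lift is the required map $w_0$.
\end{proof}

\section{Periodic families of exotic spheres}

We first show that the tail of a periodic family comes from a single compact family of diffeomorphisms. For large $b$ we can write $\Sigma^bV$ as the suspension spectrum of a $5$-connected finite complex $V_b$ on which $v$ is realised by a map of spaces. For $s\geq b$ put $V_s=\Sigma^{s-b}V_b$, so that we have maps $v\colon V_{s+d}\to V_s$.

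\begin{lemma}\label{L:compact}
There are integers $k\geq7$ and $t_1$, and a pointed map
$$
\varphi\colon Q=V_{t_1d-k}\to\Diff_\partial(D^{k-1}),
$$
with the following property. For every $n>k$ and every pointed map $e\colon S^{n-k}\to Q$, the homotopy sphere $\lambda(\varphi\circ e)$ represents, up to sign, the stable class $y\circ v^{t_1}\circ\Sigma^ke\in\pi_n^s$.
\end{lemma}

\begin{proof}
For $t_1d\geq b$ the stable map $yv^{t_1}$ is adjoint to a map $V_{t_1d}\to\Omega_0^\infty\Sph\simeq\mathrm{SG}$. Increasing $t_1$ has the effect of precomposing this with a power of $v$.

Consider the composite to $\GG/\PL$. The reduced homology of $V_{t_1d}$ is a finite $p$-group, so we may localise the target at $p$. If $p$ is odd, the composite is a class in the reduced real $K$-theory of $V_{t_1d}$, which is zero since $V$ has type at least two. If $p=2$, it is a collection of ordinary cohomology classes, and these are killed by a high power of $v$ for reasons of degree. So for large $t_1$ the composite is null, and the map to $\GG/\OO$ lifts to $\PL/\OO$.

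Since $V_{t_1d}$ is finite, the lift factors through $\PL_{k-1}/\OO_{k-1}$ for some $k\geq7$. Keeping $k$ fixed, precompose with a further power of $v$ so that $t_1d\geq b+k$. We now have a map $\Sigma^kQ\to\PL_{k-1}/\OO_{k-1}$, and we let $\varphi$ be its adjoint under Theorem \ref{T:Morlet}. By that theorem, the image of $\lambda(\varphi\circ e)$ in $\pi_n(\GG/\OO)$ is the image of $yv^{t_1}\circ\Sigma^ke$. The result follows from section \ref{S:spheres}.
\end{proof}

Putting together Theorem \ref{T:geometric} and Lemmas \ref{L:factor} and \ref{L:compact}, we arrive at

\begin{theorem}\label{T:main}
Let $p$ be any prime, let $h\geq2$ and let $(x_t)$ be a $v_h$-periodic family in $\pi_*^s$. For all sufficiently large $t$ the class $x_t$ is represented by a homotopy sphere, and every homotopy sphere representing $x_t$ has a core metric. In particular all these spheres, and all connected sums of such spheres, admit metrics of positive Ricci curvature.
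\end{theorem}

\begin{proof}
The order of the choices is important. We choose
\begin{enumerate}
\item $k$, $t_1$ and $\varphi\colon Q\to\Diff_\partial(D^{k-1})$ by Lemma \ref{L:compact};
\item $q_0$ for $\varphi$ by Theorem \ref{T:geometric}, and $r$ with $r(p^2-1)\geq q_0$;
\item $m$, $t_0$ and $w_0$ for this $r$ by Lemma \ref{L:factor};
\item $N_0$ for the bundle $E_{m,r}$ by Theorem \ref{T:geometric}.
\end{enumerate}
None of these depends on $t$. Now put $n=a+td$ and $N=n-j-k$. Suspending $w_0$ gives a stable map
$$
\Sigma^N\Th(\xi)\to V_{(t-t_0)d-k}.
$$
The dimension of the source and the connectivity of the target both differ from $td$ by a constant. So by the Freudenthal theorem, for large $t$ this is realised by a map of spaces. Take $t$ so large that also $t\geq t_0+t_1$ and $N\geq N_0$, and compose with $v^{t-t_0-t_1}$ to obtain a map of spaces $w\colon\Sigma^N\Th(\xi)\to Q$.

Stably $w\circ\Sigma^Nc$ is $\pm v^{t-t_1}i$. By Lemma \ref{L:compact} the sphere $\lambda(\varphi\circ w\circ\Sigma^Nc)$ represents $\pm yv^ti=\pm x_t$, and by Theorem \ref{T:geometric} it has a core metric. The sign is corrected by reversing the orientation. Any two spheres representing $x_t$ differ by an element of $bP_{n+1}$, so the remaining statements follow from Theorem \ref{T:subgroup}.
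\end{proof}

The restriction on $h$ is necessary. Adams' classes $\mu_{8t+1}$ form a $v_1$-periodic family on which $\alpha$ is non-zero, and the spheres representing them do not even admit positive scalar curvature \cite{Hitchin}.

The self maps of the Smith--Toda complexes $V(1)$ and $V(2)$ define the families $\beta_t$ for $p\geq5$ and $\gamma_t$ for $p\geq7$. These have heights two and three, and for $t\geq1$ their members are non-zero in $\coker J$ \cite{MRW}. So we have

\begin{corollary}
For each prime $p\geq5$ and all sufficiently large $t$, the exotic sphere of dimension $2(p^2-1)t-2p$ representing $\beta_t$ admits positive Ricci curvature. For $p\geq7$ the same is true of the exotic spheres representing $\gamma_t$. None of these bounds a parallelisable manifold.
\end{corollary}

\section{The topological Witten genus}

We return, finally, to string structures. A homotopy sphere $\Sigma$ of dimension $n\geq7$ has a unique string structure, which is induced by any framing. Its topological Witten genus \cite{AHR} is therefore the image, under the Hurewicz map $\pi_n^s\to\pi_n\tmf$, of any class which it represents. Write $\sigma(\Sigma)\in\pi_n\tmf_{(2)}$ for the $2$-primary part. The map $\tmf\to\ko$ takes $\sigma(\Sigma)$ to $\alpha(\Sigma)$.

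Behrens, Mahowald and Quigley have determined the $2$-primary Hurewicz image \cite[Theorem 1.2]{BMQ}. In degrees above three it is generated by the classes $c_4^i\eta$ and $c_4^i\eta^2$, together with the group $I$ of classes which are killed by a power of $c_4$ and whose degree is not $3$ modulo $24$. They realise $I$ by lifting finitely many classes to the type two spectrum $M(8,v_1^8)$ and applying a $v_2$-self map of degree $192$ (see \cite[\S1]{BMQ}). The product of a periodic family with a fixed stable class is again a periodic family. So $I$ is generated, as a group, by the images of finitely many $v_2$-periodic families.

\begin{corollary}\label{C:tmf}
There is an $n_0$ such that, for $n\geq n_0$ and $x\in\pi_n\tmf_{(2)}$, the following are equivalent:
\begin{enumerate}
\item $x=\sigma(\Sigma)$ for a homotopy sphere $\Sigma$ of positive Ricci curvature;
\item $x=\sigma(\Sigma)$ for a homotopy sphere $\Sigma$ of positive scalar curvature;
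\item $x\in I$.
\end{enumerate}
\end{corollary}

\begin{proof}
Clearly (1) implies (2). If (2) holds, then $x$ lies in the Hurewicz image and maps to zero in $\pi_n\ko$. The class $c_4$ maps to a Bott class, so $I$ maps to zero while $c_4^i\eta$ and $c_4^i\eta^2$ do not. This gives (3). Now choose $n_0$ so that Theorem \ref{T:main} applies to all members of degree at least $n_0$ in the finitely many families above. A class in $I$ of such a degree is then the value of $\sigma$ on a connected sum of spheres with core metrics, which gives (1).
\end{proof}

For example, $I$ is non-zero in all degrees congruent to $6$, $8$, $14$ or $20$ modulo $192$. In every sufficiently large dimension of this form there is therefore an exotic sphere of positive Ricci curvature whose topological Witten genus is non-zero, and which consequently bounds no string manifold.

\end{document}
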